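\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\ZZ{\mathcal Z}
\def\PP{\mathcal P}
\def\eps{\varepsilon}
\def\SL{\mathrm{SL}_2(\mathbb R)}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{lemma}[lem]{Lemma}
\newtheorem{corollary}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Anderson localization for non-deterministic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator
\[
(H_\omega u)(n)=u(n+1)+u(n-1)+\omega_nu(n)
\]
on $\ell^2(\Z)$, where $(\omega_n)$ is a stationary ergodic sequence with a finite logarithmic moment. We prove that if the sequence is non-deterministic, then $H_\omega$ almost surely has pure point spectrum with exponentially decaying eigenfunctions wherever the Lyapunov exponent is positive. If some finite block of the sequence is not determined by the remaining terms, then localization holds on the whole spectrum. No independence, mixing or regularity of the distribution is assumed. Applications include independent potentials with heavy tails, all absolutely regular potentials with a logarithmic moment, and finite-valued potentials with long-range correlations.
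\end{abstract}

\maketitle

\section{Introduction}

Kotani's theorem is the basic link between the randomness of a one-dimensional potential and the spectrum of its Schr\"odinger operator. To describe it, let $\Omega=\R^{\Z}$, let $(T\omega)_n=\omega_{n+1}$ be the shift, and let $\mu$ be an ergodic $T$-invariant Borel probability measure on $\Omega$. Each $\omega\in\Omega$ defines a self-adjoint operator on $\ell^2(\Z)$ by
\[
(H_\omega u)(n)=u(n+1)+u(n-1)+\omega_nu(n).
\]
The potential is called \emph{non-deterministic} if its past does not determine its future. The theorem of Kotani \cite{Ko}, in the discrete form due to Simon \cite{Si83}, says that a bounded non-deterministic potential has a positive Lyapunov exponent at Lebesgue almost every energy. Hence $H_\omega$ almost surely has no absolutely continuous spectrum.

This does not distinguish between point spectrum and singular continuous spectrum. The problem that remains is to decide how much randomness forces \emph{Anderson localization}, that is, the existence of an orthonormal basis of exponentially decaying eigenfunctions. A positive Lyapunov exponent is not enough in general, as the almost Mathieu operator with a Liouville frequency shows \cite{AS}. Mixing of the underlying system is not enough either \cite{FQ}.

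There are two classical answers. The first comes from the spectral averaging method of Kotani, Simon--Wolff \cite{SW} and Delyon--L\'evy--Souillard \cite{DLS}. It allows arbitrary correlations but needs a density.

\begin{theorem}[\cite{Si85}]\label{tSW}
Let the potential be bounded. Suppose that, with positive probability, the conditional law of $(\omega_0,\omega_1)$ given all other coordinates has an absolutely continuous component. Then $H_\omega$ has pure point spectrum for $\mu$-almost every $\omega$.
\end{theorem}

The second is due to Carmona--Klein--Martinelli. It allows singular distributions but needs independence.

\begin{theorem}[\cite{CKM}]\label{tCKM}
Let the $\omega_n$ be independent, identically distributed and non-constant, with $\int|\omega_0|^\eta d\mu<\infty$ for some $\eta>0$. Then $H_\omega$ has Anderson localization for $\mu$-almost every $\omega$.
\end{theorem}

Theorem \ref{tCKM} was extended to random word models by Damanik--Sims--Stolz \cite{DSS} and to independent non-stationary potentials by Gorodetski--Kleptsyn \cite{GK}. Hurtado \cite{Hu} weakened the moment assumption to the integrability of a sufficiently high power of $\log(1+|\omega_0|)$. Potentials generated by uniformly hyperbolic maps were treated, under various restrictions, by Bourgain--Schlag \cite{BS}, Avila--Damanik--Zhang \cite{ADZ1,ADZ2} and Peng--Wang--Piao \cite{PPW}. For weak potentials with polynomially decaying correlations, Sadel--Schulz-Baldes \cite{SSB} obtained positive exponents and logarithmic bounds on transport, but not point spectrum.

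To our knowledge, every existing proof for singular distributions uses independence or a strong quantitative substitute for it. In this paper we show that neither a density nor any such substitute is needed.

\medskip

For $a\in\R$, $z\in\C$ and a word $w=w_0\dots w_{k-1}$ of real numbers, put
\[
M_a(z)=\begin{pmatrix}z-a&-1\\1&0\end{pmatrix},\qquad M_w(z)=M_{w_{k-1}}(z)\cdots M_{w_0}(z).
\]
For an interval of integers $I=[a,b)$, write $|I|=b-a$ and $A_I(\omega,z)=M_{\omega_a\dots\omega_{b-1}}(z)$. We abbreviate $A_{[0,n)}$ to $A_n$. The Lyapunov exponent and its zero set are
\[
L(z)=\lim_{n\to\infty}\frac1n\int\log\|A_n(\omega,z)\|\,d\mu(\omega),\qquad \ZZ=\{E\in\R:L(E)=0\}.
\]
The hypotheses on $\mu$ are as follows.

\medskip
\noindent{\bf Condition I (Integrability):} $\int\log(1+|\omega_0|)\,d\mu<\infty$.

\medskip
\noindent{\bf Condition II (Non-determinism):} for at least one of the two sequences $(\omega_n)_{n<0}$ and $(\omega_n)_{n>0}$, the coordinate $\omega_0$ is not almost surely equal to a measurable function of that sequence.

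\medskip
\noindent{\bf Condition III (Two-sided non-determinism):} for some $k\ge1$, the block $(\omega_n)_{n\in[0,k)}$ is not almost surely equal to a measurable function of $(\omega_n)_{n\notin[0,k)}$.

\medskip

Condition I is the usual assumption under which $L$ is defined, and Condition III implies Condition II. We prove the following.

\begin{theorem}\label{main}
Let $\mu$ be ergodic and satisfy Conditions \textup{I} and \textup{II}. There is a Borel set $\PP\subset\R$ of zero logarithmic capacity such that the following hold for $\mu$-almost every $\omega$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every real $E\notin\ZZ\cup\PP$, every non-zero polynomially bounded solution of $H_\omega u=Eu$ satisfies
\begin{equation}\label{rate}
\lim_{|n|\to\infty}\frac1{|n|}\log\big(|u(n)|+|u(n-1)|\big)=-L(E).
\end{equation}
\item The spectral subspace of $H_\omega$ corresponding to $\{E:L(E)>0\}$ has an orthonormal basis of eigenfunctions satisfying \eqref{rate}.
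\item If Condition \textup{III} also holds, then $\ZZ$ is finite and this subspace is all of $\ell^2(\Z)$. In particular, $H_\omega$ has Anderson localization.
\end{enumerate}
\end{theorem}

For a finite-valued potential, the entropy of $\mu$ is the conditional entropy of $\omega_0$ given the past. This gives the next statement at once.

\begin{corollary}
If an ergodic potential takes finitely many values and has positive entropy, then almost surely it has pure point spectrum with exponentially decaying eigenfunctions on $\{E:L(E)>0\}$.
\end{corollary}

The following remarks place Theorem \ref{main} among the earlier results and record its limits.

\begin{remark}[Kotani \cite{Ko}, Simon \cite{Si83,Si85}, Carmona--Klein--Martinelli \cite{CKM}]\
\begin{itemize}
\item The hypotheses of Theorems \ref{tSW} and \ref{tCKM} each imply Conditions I and III, so part (c) contains both theorems.
\item Under the hypothesis of Kotani's theorem, part (b) confines any continuous spectral measure to the non-random Lebesgue null set $\ZZ$. We do not know whether $\ZZ$ can carry spectral measure when Condition II holds and Condition III fails.
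\end{itemize}
\end{remark}

\begin{remark}[Avila--Damanik--Zhang \cite{ADZ1,ADZ2}]
These authors work on a subshift of finite type with a fixed point. For localization they require the bounded distortion property $\mu(B\cap B')\asymp\mu(B)\mu(B')$, for intersecting cylinders $B,B'$ on disjoint intervals.
\begin{itemize}
\item Their spectral localization theorem for locally constant sampling functions is a special case of part (c); see Section \ref{sfinite}. An example in \cite{ADZ1} shows that $\ZZ$ need not be empty in that case.
\item They also prove exponential large deviation estimates and dynamical localization away from finitely many energies. We claim neither in our generality.
\end{itemize}
\end{remark}

\begin{remark}[Hussain--Li--Simmons--Wang \cite{HLSW}]
Our starting point is the treatment of recurrence sets in \cite{HLSW}. The event $d(T^nx,x)<\psi(n)$ asks an orbit to hit a target that moves with $x$. Those authors cut the space into small balls and replace the moving target on each ball by a fixed, slightly larger one. They then apply mixing on each ball and add up the errors.

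The obstruction to localization has the same form. It is the event that a distant block of the potential resonates at an energy selected by the block at the origin. We cut the energy axis into small cells and freeze the target on each cell (Lemma \ref{freeze}).
\end{remark}

\begin{remark}[The method]
There are exponentially many cells and no mixing is available, so we cannot afford any additive error. Instead we bound the probability of a fixed target \emph{conditionally on the entire past}. The bound holds on a set of typical orbits which is the same for all nearby energies, and the complement of this set is removed once, by Birkhoff's theorem. The conditional bound requires that the past cannot predict the contracting direction of the transfer matrices. We show by potential theory that Condition II guarantees this outside a set of energies of zero capacity.

Several ingredients have earlier sources. The exclusion of double resonances is the scheme of \cite{BS,BDF,JZ}. Uniform growth of vectors goes back to Furstenberg--Kifer \cite{FK}, and the passage from such a property to large deviations has a counterpart in \cite{ADZ2}. Lemma \ref{upper} is a version of a bound of Craig--Simon \cite{CS}, and the use of upper envelopes follows Simon \cite{Si07}. Part (c) combines Ledrappier's invariance principle \cite{Le} with analyticity in the energy, as is done in \cite{ADZ1}.
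\end{remark}

\section{Proof of Theorem \ref{main}}

The proof occupies five subsections. Conditions I and II are assumed throughout, and Condition III enters only at the very end. We call a set \emph{polar} if it has zero logarithmic capacity. The following standard facts will be used.

\begin{enumerate}[label=(F\arabic*)]
\item \emph{Thouless formula} \cite{CS,CL}. The density of states $N(B)=\int\langle\delta_0,1_B(H_\omega)\delta_0\rangle\,d\mu$ satisfies $\int\log(1+|E|)\,dN<\infty$, and $L(z)=\int\log|z-E|\,dN(E)$ for all $z\in\C$. So $L$ is subharmonic on $\C$ and harmonic on $\C\setminus\R$.
\item \emph{Generalized eigenfunctions} \cite{CL}. The spectral measures of $H_\omega$ are carried by the set of $E$ for which $H_\omega u=Eu$ has a non-zero polynomially bounded solution.
\item \emph{Polar sets and upper envelopes} \cite[Chapter 3]{Ra}. A Borel set is polar if and only if it is null for every compactly supported finite measure of finite logarithmic energy. If subharmonic functions $v_n$ are locally uniformly bounded above and $v=\limsup v_n$, then the upper semicontinuous regularization $v^*$ is subharmonic (or identically $-\infty$), and $v=v^*$ outside a polar set.
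\end{enumerate}

Since $L\ge0$, (F1) shows that the restriction of $N$ to any compact interval has finite energy. Thus $N$ vanishes on Borel polar sets. By stationarity,
\begin{equation}\label{nopolar}
B\subset\R\text{ Borel and polar}\quad\Longrightarrow\quad 1_B(H_\omega)=0\ \text{ for almost every }\omega .
\end{equation}

The reflection $\omega_n\mapsto\omega_{-n}$ replaces $H_\omega$ by a unitarily equivalent operator and preserves $N$, hence also $L$. So we may assume that $\omega_0$ is not determined by $(\omega_n)_{n<0}$. Put
\[
\F_j=\sigma(\omega_n:n<j),
\]
and let $\mu_\omega$ be a regular conditional probability of $\mu$ given $\F_0$.

\subsection{Upper bounds for $\|A_I\|$}

For $A\in\SL$ we have $\|A^{-1}\|=\|A\|$. For $A,B\in\SL$ and $v\in\R^2$ we also have
\begin{equation}\label{three}
\|v\|\,\|AB\|\le\|Av\|\,\|B\|+\|A\|\,\|B^{-1}v\|.
\end{equation}
To see this, apply the identity $\det(x,y)v=\det(x,v)y+\det(v,y)x$ to $x=A^{-1}e$ and $y=Be'$, and maximize over unit vectors $e,e'$.

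Birkhoff's theorem for $T$ and $T^{-1}$ shows that, for each $\varphi\in L^1(\mu)$ and almost every $\omega$,
\begin{equation}\label{birk}
\max_{I\subset[-n,n]}\Big|\sum_{j\in I}\varphi(T^j\omega)-|I|\int\varphi\,d\mu\Big|=o(n).
\end{equation}
In particular $\max_{|j|\le n}|\varphi(T^j\omega)|=o(n)$. For $p\in\N$ the function $g_p(\omega)=\log(p+2+|\omega_0|)$ is integrable, and it bounds $\log\|M_{\omega_0}(z)^{\pm1}\|$ for $|z|\le p$.

\begin{lemma}\label{upper}
For almost every $\omega$ the following holds. For every $z\in\C$, every $\eps>0$ and all large $n$,
\[
\log\|A_I(\omega,z)\|\le L(z)|I|+\eps n\quad\text{for all intervals }I\subset[-n,n].
\]
\end{lemma}

\begin{proof}
Let $R\in\N$, and let $D\subset\{|z|\le p\}$ be a closed disc with rational centre and radius. Put $\varphi=\max_{z\in D}\log\|A_R(\cdot,z)\|\ge0$. For each residue modulo $R$, cut $I$ into blocks of length $R$ starting at points of that residue, together with at most two shorter end pieces. Averaging over the residues gives, for $z\in D$,
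\[
\log\|A_I(\omega,z)\|\le\frac1R\sum_{j\in I}\varphi(T^j\omega)+2R\max_{j\in I}g_p(T^j\omega).
\]
Almost every $\omega$ satisfies \eqref{birk} for all of these countably many functions $\varphi$ and $g_p$. Given $z$ and $\eps$, choose first $R$ and then, by dominated convergence, $D\ni z$ such that $R^{-1}\int\varphi\,d\mu<L(z)+\eps/4$. The bound follows.
\end{proof}

\subsection{The contracting direction is unpredictable}

Let $E\in\R\setminus\ZZ$. By Oseledets' theorem there is a measurable line $s(\omega)\in\R\mathbb P^1$, depending on $E$, such that almost surely
\[
A_n(\omega,E)s(\omega)=s(T^n\omega),\qquad \lim_{n\to\infty}\frac1n\log\|A_n(\omega,E)s(\omega)\|=-L(E).
\]
Inside a norm or a determinant, a line stands for a unit vector spanning it. Let $\nu_\omega$ be the conditional law of $s$ given $\F_0$. This subsection is devoted to the following statement.

\begin{proposition}\label{noatoms}
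There is a Borel polar set $\PP\subset\R$ such that, for each real $E\notin\ZZ\cup\PP$, the measure $\nu_\omega$ has no atoms for almost every $\omega$.
\end{proposition}

We compare two futures of the same past. Let $\widetilde\mu=\int\mu_\omega\times\mu_\omega\,d\mu(\omega)$. This is a measure on pairs $(\omega,\omega')$ with both marginals equal to $\mu$, and Condition II says that $\widetilde\mu(\omega_0\ne\omega_0')>0$. With $e_2=(0,1)^t$, define the real polynomials
\[
W_n(z)=\det\big(A_n(\omega,z)^{-1}e_2,\ A_n(\omega',z)^{-1}e_2\big).
\]

\begin{lemma}\label{wronskian}
For $\widetilde\mu$-almost every pair with $\omega_0\neq\omega_0'$,
\[
\limsup_{n\to\infty}\frac1{2n}\log|W_n(z)|=L(z)
\]
for all $z$ outside a polar set, which may depend on the pair.
\end{lemma}

\begin{proof}
The functions $v_n=\frac1{2n}\log|W_n|$ are subharmonic. By \eqref{birk} applied to the $g_p$, they are locally uniformly bounded above. Let $v=\limsup v_n$. Lemma \ref{upper} gives $v\le L$, and so $v^*\le L$ because $L$ is upper semicontinuous.

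Let $P_I(z)$ be the characteristic polynomial of the restriction of $H_\omega$ to $I$, and let $P'_I(z)$ be the same for $\omega'$. For $b-a\ge2$,
\[
A_{[a,b)}=\begin{pmatrix}P_{[a,b)}&-P_{[a+1,b)}\\ P_{[a,b-1)}&-P_{[a+1,b-1)}\end{pmatrix},\qquad P_{[a,b)}=(z-\omega_a)P_{[a+1,b)}-P_{[a+2,b)},
\]
where $P_\emptyset=1$. Hence $A_n^{-1}e_2=(P_{[1,n)},P_{[0,n)})^t$, and
\begin{equation}\label{W}
W_n=P_{[1,n)}P'_{[1,n)}\left(\omega_0-\omega_0'+\frac{P_{[2,n)}}{P_{[1,n)}}-\frac{P'_{[2,n)}}{P'_{[1,n)}}\right).
\end{equation}
If $I^-$ is $I$ with one endpoint removed, then $P_{I^-}/P_I$ is a diagonal entry of the resolvent of a symmetric matrix. Its modulus is therefore at most $1/|\operatorname{Im}z|$.

Take $z=ik$ with an integer $k\ge\max\{1,4/|\omega_0-\omega_0'|\}$. The bracket in \eqref{W} has modulus at least $|\omega_0-\omega_0'|/2$. Also $\|A_{[1,n)}\|\le2|P_{[1,n)}|$, and likewise for $\omega'$. By the subadditive ergodic theorem, almost surely $n^{-1}\log\|A_{[1,n)}(\cdot,ik)\|\to L(ik)$ for all $k\in\N$. It follows that $v(ik)\ge L(ik)$.

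Thus $v^*-L$ is a non-positive subharmonic function on the upper half-plane which vanishes at $ik$. By the maximum principle it vanishes on that half-plane, and by symmetry also on the lower one. Subharmonic functions that agree almost everywhere are equal, so $v^*=L$ on $\C$. Now apply (F3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{noatoms}]
Define the Borel set
\[
\PP=\Big\{E\in\R\setminus\ZZ:\ \limsup_{n\to\infty}\frac1{2n}\log|W_n(E)|\le0\ \text{ for $\widetilde\mu$-almost every pair}\Big\}.
\]
Let $\rho$ be a compactly supported finite measure of finite energy. By Fubini's theorem, for $\widetilde\mu$-almost every pair the upper limit is smaller than $L(E)$ at $\rho$-almost every $E\in\PP$. By Lemma \ref{wronskian}, for a set of pairs of positive measure it equals $L(E)$ at $\rho$-almost every $E$. Hence $\rho(\PP)=0$, and $\PP$ is polar.

Now let $E\notin\ZZ$, and suppose that $\nu_\omega$ has an atom with positive probability. We show that $E\in\PP$. Choose an $\F_0$-measurable line $t(\omega)$ which is an atom of $\nu_\omega$ whenever there is one, for instance the heaviest atom of smallest angle in $[0,\pi)$. Then $\mu(s=t)>0$. Put $h(\omega)=\nu_\omega(\{s(\omega)\})$.

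By stationarity, $\nu_{T^n\omega}$ is the conditional law of $s\circ T^n=A_ns$ given $\F_n$. The line $A_nt$ is $\F_n$-measurable. Therefore, almost surely on $\{s=t\}$,
\[
h(T^n\omega)=\nu_{T^n\omega}\big(\{A_n(\omega,E)t(\omega)\}\big)=\mu(s=t\mid\F_n)(\omega).
\]
By martingale convergence, the right side tends to $1$ almost surely on $\{s=t\}$. Birkhoff's theorem then forces $\int h\,d\mu=1$. So $\nu_\omega$ is almost surely the point mass at $s(\omega)$, and $s(\omega)=s(\omega')$ for $\widetilde\mu$-almost every pair.

Write $A_n'=A_n(\omega',E)$ and apply \eqref{three} to this common direction $s$. We obtain
\[
|W_n(E)|\le\|A_n(A_n')^{-1}\|\le\|A_ns\|\,\|A_n'\|+\|A_n\|\,\|A_n's\|=e^{o(n)}.
\]
Hence $E\in\PP$.
\end{proof}

\subsection{The conditional measure of a fixed target}

The next proposition takes the place of a mixing assumption.

\begin{proposition}\label{target}
Let $E_0\in\R\setminus(\ZZ\cup\PP)$ and $0<\gamma<L(E_0)$. There are a compact interval $K$ of length at most $1$ with $E_0$ in its interior, constants $\eps,c,C>0$, and Borel sets $\Omega_I\subset\Omega$ indexed by the finite intervals of integers, with the following properties.
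\begin{enumerate}[label=\textup{(\roman*)}]
\item For almost every $\omega$, every $\delta>0$ and all large $n$, we have $\omega\in\Omega_I$ whenever $I\subset[-n,n]$ and $|I|\ge\delta n$.
\item If $\omega\in\Omega_I$, then $E\mapsto A_I(\omega,E)$ has Lipschitz constant at most $e^{C|I|}$ on $K$.
\item For each $E\in K$ and $I=[a,b)$, the set
\[
B_I(E)=\big\{\omega\in\Omega_I:\|A_I(\omega,E)\|\le e^{(\gamma+\eps)|I|}\big\}
\]
satisfies $\mu(B_I(E)\mid\F_a)\le Ce^{-c|I|}$ almost surely.
\end{enumerate}
\end{proposition}

We first show that, in conditional mean, no vector chosen with knowledge of the past can avoid growing.

\begin{lemma}\label{growth}
For $E_0\in\R\setminus(\ZZ\cup\PP)$,
\[
\liminf_{R\to\infty}\frac1R\int\Big(\inf_{\|v\|=1}\int\log\|A_R(\cdot,E_0)v\|\,d\mu_\omega\Big)d\mu(\omega)\ge L(E_0).
\]
\end{lemma}

\begin{proof}
Write $L=L(E_0)$, $X_R=\log\|A_R\|$ and $Y_R=-\log\|A_Rs\|$. Both $X_R/R$ and $Y_R/R$ tend to $L$ almost surely. Their absolute values are dominated by Birkhoff averages of some $g_p$, which are uniformly integrable. So both converge in $L^1$.

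For a unit vector $v$ we have $\|A_Rv\|\ge\|A_R\|^{-1}$ and $\|A_Rv\|\,\|A_Rs\|\ge|\det(v,s)|$. Hence, for $0<\eta<1$,
\[
\log\|A_Rv\|\ge RL-|X_R-RL|-|Y_R-RL|+\log\eta-2RL\cdot 1_{\{|\det(v,s)|<\eta\}}.
\]
Put $q_\eta(\omega)=\sup_{\|v\|=1}\nu_\omega\{t:|\det(v,t)|<\eta\}$. Integrate the last inequality against $\mu_\omega$, take the infimum over $v$, and integrate against $\mu$. This shows that the lower limit in the lemma is at least $L-2L\int q_\eta\,d\mu$. By Proposition \ref{noatoms} and compactness of $\R\mathbb P^1$, we have $q_\eta\to0$ almost surely as $\eta\to0$. Bounded convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{target}]
Put $\eps=(L(E_0)-\gamma)/5$ and $g=g_p$ with $p\ge|E_0|+1$. Fix $R$ for which the outer integral in Lemma \ref{growth} exceeds $(\gamma+4\eps)R$.

We truncate the potential. For $\Lambda>0$ let $\Omega'=\{\omega:\max_{0\le j<R}|\omega_j|\le\Lambda\}$. For $|E-E_0|\le1$ and $\|v\|=1$, set
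\[
\chi(\omega,E,v)=1_{\Omega'}(\omega)\log\|A_R(\omega,E)v\|,\qquad G(\omega)=1_{\Omega\setminus\Omega'}(\omega)\sum_{j=0}^{R-1}g(T^j\omega).
\]
Then $\big|\log\|A_Rv\|-\chi\big|\le G$, and $\int G\,d\mu\to0$ as $\Lambda\to\infty$. For fixed $\Lambda$, the function $\chi$ is bounded and is Lipschitz in $(E,v)$ uniformly in $\omega$. So we can choose $\Lambda$ large, and then $K$ small, such that the integrable function
\[
\varphi(\omega)=\inf_{E\in K,\ \|v\|=1}\int\chi(\cdot,E,v)\,d\mu_\omega-G(\omega)
\]
satisfies $\int\varphi\,d\mu>(\gamma+4\eps)R$.

For $I=[a,b)$, let $\Omega_I$ be the set of $\omega$ such that
\begin{gather}
\sum_{j=a}^{b-R}\varphi(T^j\omega)\ge(\gamma+3\eps)R|I|,\label{typ1}\\
2R\max_{j\in I}g(T^j\omega)\le\eps|I|,\qquad \sum_{j\in I}g(T^j\omega)\le\Big(1+\int g\,d\mu\Big)|I|.\label{typ2}
\end{gather}
Property (i) follows from \eqref{birk}. The derivative $\partial_EA_I$ is a sum of $|I|$ products, each of norm at most $\exp\sum_{j\in I}g(T^j\omega)$. This gives (ii).

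To prove (iii), fix $E\in K$ and a residue class modulo $R$. Let $j_1<\dots<j_k$ be its elements in $[a,b-R]$. Let $v_1=(1,0)^t$, and let $v_{i+1}$ be the normalization of $A_R(T^{j_i}\omega,E)v_i$. Then $v_i$ is $\F_{j_i}$-measurable. By stationarity,
\[
D_i(\omega)=\chi(T^{j_i}\omega,E,v_i(\omega))-\int\chi(\cdot,E,v_i(\omega))\,d\mu_{T^{j_i}\omega}
\]
has conditional mean zero given $\F_{j_i}$. It is $\F_{j_i+R}$-measurable and bounded by $2\|\chi\|_\infty$. Since $k\le|I|$, the Azuma--Hoeffding inequality gives
\begin{equation}\label{azuma}
\mu\Big(\sum_{i=1}^kD_i\le-\eps|I|\ \Big|\ \F_a\Big)\le e^{-c|I|},\qquad c=\frac{\eps^2}{8\|\chi\|_\infty^2}.
\end{equation}

The blocks $[j_i,j_i+R)$ cover $I$ apart from two end pieces of length less than $R$. So for $\omega\in\Omega_I$, using \eqref{typ2},
\begin{align*}
\log\|A_I(\omega,E)\|&\ge\sum_{i=1}^k\log\|A_R(T^{j_i}\omega,E)v_i\|-\eps|I|\\
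&\ge\sum_{i=1}^kD_i+\sum_{i=1}^k\varphi(T^{j_i}\omega)-\eps|I|.
\end{align*}
By \eqref{typ1}, at least one residue class has $\sum_i\varphi(T^{j_i}\omega)\ge(\gamma+3\eps)|I|$. If $\omega\in B_I(E)$, then $\sum_iD_i\le-\eps|I|$ for that class. Summing \eqref{azuma} over the $R$ classes proves (iii).
\end{proof}

\subsection{Estimating the measure of double resonances}

Fix $\gamma$, $K$, $\eps$, $c$ and $C$ as in Proposition \ref{target}, and put $\theta=c/(C+c)$. The resonant energies of an interval $I$ form the set
\[
S_I(\omega)=\big\{E\in K:\|A_I(\omega,E)\|\le e^{\gamma|I|}\big\}.
\]

\begin{proposition}\label{double}
For almost every $\omega$, every $\delta>0$ and all large $n$, we have
\[
S_I(\omega)\cap S_J(\omega)=\emptyset
\]
for all intervals $I,J\subset[-n,n]$ with $\max I<\min J$ and $\delta n\le|J|\le\theta|I|$.
\end{proposition}

Proposition \ref{target} does not apply directly, because the energy at which $J$ is tested depends on $\omega$. Divide $K$ into $\lceil e^{C|J|}\rceil$ closed intervals of equal length, which we call \emph{cells}. Let $E_Q$ be the left endpoint of the cell $Q$. On each cell the target can be frozen.

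\begin{lemma}\label{freeze}
If $e^{\eps|J|}\ge2$, then for every cell $Q$,
\[
\{\omega\in\Omega_J:S_J(\omega)\cap Q\ne\emptyset\}\subset B_J(E_Q).
\]
\end{lemma}

\begin{proof}
The length of $Q$ is at most $e^{-C|J|}$. For $\omega$ in the set on the left, Proposition \ref{target}(ii) gives $\|A_J(\omega,E_Q)\|\le e^{\gamma|J|}+1\le e^{(\gamma+\eps)|J|}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
Fix $I,J$ with $\max I<\min J$, $|J|\le\theta|I|$ and $e^{\eps|J|}\ge2$. For $A\in\SL$ we have $\|A\|^2+\|A\|^{-2}=\tr(A^tA)$. So $S_I(\omega)$ is the intersection of $K$ with a sublevel set of a polynomial of degree $2|I|$. In particular it has at most $2|I|$ connected components.

Let $F_Q$ be the event that $S_I(\omega)$ meets the cell $Q$ and meets at most $2|I|$ cells in total. Then
\[
F_Q\in\F_{\min J}\qquad\text{and}\qquad\sum_Q\mu(F_Q)\le2|I|.
\]
Suppose that $\omega\in\Omega_I\cap\Omega_J$ and $S_I(\omega)\cap S_J(\omega)\neq\emptyset$. We distinguish two cases.

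\medskip
\noindent{\bf Case (i): $S_I(\omega)$ contains an endpoint $E$ of a cell.} Then $\omega\in B_I(E)$. There are at most $3e^{C|J|}$ endpoints. By Proposition \ref{target}(iii) and the choice of $\theta$, this case has measure at most
\[
3Ce^{C|J|-c|I|}\le3Ce^{-c|J|}.
\]

\noindent{\bf Case (ii): $S_I(\omega)$ contains no endpoint of a cell.} Then each component of $S_I(\omega)$ lies in the interior of one cell. Choose a cell $Q$ meeting $S_I(\omega)\cap S_J(\omega)$. By Lemma \ref{freeze}, $\omega\in F_Q\cap B_J(E_Q)$. Conditioning on $\F_{\min J}$, we see that this case has measure at most
\[
\sum_Q\mu\big(F_Q\cap B_J(E_Q)\big)\le Ce^{-c|J|}\sum_Q\mu(F_Q)\le2C|I|e^{-c|J|}.
\]

Together,
\[
\mu\big(\Omega_I\cap\Omega_J\cap\{S_I\cap S_J\ne\emptyset\}\big)\le5C|I|e^{-c|J|}.
\]
For fixed rational $\delta>0$, the sum of these bounds over the pairs in the statement is $O(n^5e^{-c\delta n})$, which is summable in $n$. The Borel--Cantelli lemma and Proposition \ref{target}(i) give the result.
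\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

We treat the energies with positive and with zero exponent separately.

\subsubsection{Positive exponent}
For each rational $\gamma>0$, the set $\{E\notin\PP:L(E)>\gamma\}$ is covered by the interiors of the intervals $K$ from Proposition \ref{target}, hence by countably many of them. Fix $\omega$ satisfying Lemma \ref{upper}, and also Proposition \ref{double} for all of these countably many pairs $(\gamma,K)$.

Let $E\notin\ZZ\cup\PP$ and $L=L(E)$. Let $u$ be a non-zero polynomially bounded solution. Taking real and imaginary parts, we may assume that $u$ is real. The vectors $U(m)=(u(m),u(m-1))^t$ are non-zero and satisfy $U(b)=A_{[a,b)}U(a)$. By \eqref{three},
\begin{equation}\label{convex}
\|U(m)\|\,\|A_{[m-\ell,m+\ell)}\|\le\|U(m+\ell)\|\,\|A_{[m-\ell,m)}\|+\|A_{[m,m+\ell)}\|\,\|U(m-\ell)\|.
\end{equation}
Choose a rational $\gamma\in(L/2,L)$ and one of the corresponding intervals $K$ containing $E$. Taking $m=0$ in \eqref{convex} and using Lemma \ref{upper}, we get $\|A_{[-\ell,\ell)}\|\le e^{(L+o(1))\ell}$. Since $L<2\gamma$,
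\begin{equation}\label{centre}
E\in S_{[-p,p)}(\omega)\quad\text{for all large }p.
\end{equation}

Put $\ell_m=\lfloor\theta|m|/4\rfloor$ and $I_m=[m-\ell_m,m+\ell_m)$. For large $|m|$, apply Proposition \ref{double} with $n=2|m|$, $\delta=\theta^2/8$ and the following intervals:
\begin{itemize}
\item if $m>0$, take $I=[-p,p)$ with $p=\lfloor m/2\rfloor$, and $J=I_m$;
\item if $m<0$, take $I=I_m$, and $J=[-p,p)$ with $p=\lfloor\theta\ell_m\rfloor$.
\end{itemize}
In both cases \eqref{centre} gives $E\notin S_{I_m}(\omega)$, that is, $\|A_{I_m}\|>e^{2\gamma\ell_m}$.

Fix $0<\kappa<2\gamma-L$. By \eqref{convex} and Lemma \ref{upper}, there is $m_0$ such that for $|m|>m_0$ we have $\ell_m\ge1$ and
\[
\|U(m)\|\le e^{-\kappa\ell_m}\max\big\{\|U(m-\ell_m)\|,\|U(m+\ell_m)\|\big\}.
\]
Starting from $m$, move to a point attaining this maximum, and repeat until $[-m_0,m_0]$ is reached. After travelling a total distance $d$, we are at a point $m'$ with
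\[
|m'-m|\le d\qquad\text{and}\qquad\|U(m)\|\le e^{-\kappa d}\|U(m')\|.
\]
If the process never stopped, then $d\to\infty$ and the polynomial bound would give $U(m)=0$. So it stops, with $d\ge|m|-m_0$. Hence $\|U(m)\|=O(e^{-\kappa|m|})$. Letting $\gamma\uparrow L$, we can take $\kappa$ arbitrarily close to $L$.

Conversely, $\|U(0)\|\le\|A_I\|\,\|U(m)\|$, where $I$ is the interval between $0$ and $m$. So Lemma \ref{upper} gives $\|U(m)\|\ge e^{-(L+o(1))|m|}$. This proves (a).

By \eqref{nopolar}, almost surely $1_\PP(H_\omega)=0$. By (F2) and (a), the spectral measures restricted to $\R\setminus\ZZ$ are then carried by eigenvalues whose eigenfunctions satisfy \eqref{rate}. There are only countably many eigenvalues, so (b) follows.

\subsubsection{Zero exponent}
Assume Condition III. In view of \eqref{nopolar} and (b), it remains to prove that $\ZZ$ is finite.

Call a pair of words \emph{reduced} if they have the same length, at least $3$, and differ both in their first and in their last letters.

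\begin{lemma}\label{algebra}
Let $(x,x')$ and $(y,y')$ be reduced pairs, and let $w$ be any word. Put
\[
G_1=M_wM_{x'}M_x^{-1}M_w^{-1},\qquad G_2=M_y^{-1}M_{y'}.
\]
Then $G_1(E)$ and $G_2(E)$ preserve a common probability measure on $\R\mathbb P^1$ for only finitely many $E\in\R$.
\end{lemma}

\begin{proof}
The polynomial $\Delta=\det(G_1^2G_2^2-G_2^2G_1^2)$ vanishes exactly where $G_1^2$ and $G_2^2$ have a common eigenvector in $\C^2$. By Furstenberg's lemma \cite{Fu}, a subgroup of $\SL$ preserving a probability measure on $\R\mathbb P^1$ is either conjugate to a group of rotations or preserves a set of one or two lines. In each case the squares of its elements have a common complex eigenvector. It therefore suffices to show that $\Delta(E)\ne0$ for large $E>0$.

First we check that $\tr G_1$ and $\tr G_2$ are non-zero for large $E$. Write $y=a\,r\,b$ and $y'=a'r'b'$, where $a,b,a',b'$ are letters and $r,r'$ have length $q\ge1$. Then
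\[
\tr G_2=\tr\left[\begin{pmatrix}1&a-a'\\0&1\end{pmatrix}M_r^{-1}\begin{pmatrix}1&0\\b'-b&1\end{pmatrix}M_{r'}\right].
\]
As $E\to\infty$ we have $E^{-q}M_{r'}\to\operatorname{diag}(1,0)$ and $E^{-q}M_r^{-1}\to\operatorname{diag}(0,1)$. So
\[
E^{-2q}\tr G_2\longrightarrow(a-a')(b'-b)\neq0.
\]
The same computation applies to $\tr G_1=\tr(M_x^{-1}M_{x'})$. Since $G_i^2=(\tr G_i)G_i-\mathrm{Id}$, the matrices $G_i^2$ and $G_i$ have the same eigenvectors for large $E$.

Next, $M_a$ acts on the Riemann sphere by $\phi_a(t)=E-a-1/t$, with inverse $\phi_a^{-1}(t)=1/(E-a-t)$. Write $\phi_x$ for the action of $M_x$. For large $E$ and each of the finitely many letters involved, $\phi_a$ maps $\{|t|\ge1\}$ into $\{|t|\ge E/2\}$, and $\phi_a^{-1}$ maps $\{|t|\le1\}$ into $\{|t|\le2/E\}$.

For $|t|\ge1$, including $t=\infty$, it follows that $\phi_y(t)-\phi_{y'}(t)=b'-b+O(1/E)\neq0$. So all fixed points of $G_2$ lie in $\{|t|<1\}$. For $|t|\le1$,
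\[
\frac1{\phi_x^{-1}(t)}-\frac1{\phi_{x'}^{-1}(t)}=x_0'-x_0+O(1/E)\ne0 .
\]
So all fixed points of $M_{x'}M_x^{-1}$ lie in $\{|t|>1\}$. This region is mapped into itself by $\phi_w$, so it also contains the fixed points of $G_1$. Thus $G_1$ and $G_2$ have no common eigenvector, and $\Delta(E)\ne0$.
\end{proof}

We use the invariance principle in the following form.

\begin{theorem}[\cite{Le}; see also \cite{AV}]\label{ledr}
Let $S$ be an invertible ergodic transformation of a standard probability space. Let $A$ be an $\SL$-valued function with $\log\|A\|$ integrable and with zero Lyapunov exponent over $S$. Suppose that $A$ is measurable with respect to a $\sigma$-algebra $\mathcal G$ such that $S^{-1}\mathcal G\subset\mathcal G$ and the iterates of $\mathcal G$ generate. Then every measurable family $m(\omega)$ of probability measures on $\R\mathbb P^1$ with $A(\omega)_*m(\omega)=m(S\omega)$ almost surely is $\mathcal G$-measurable modulo null sets.
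\end{theorem}

Suppose that $\ZZ$ contains a countably infinite set $\ZZ_0$, and let $E\in\ZZ_0$. The skew product $(\omega,t)\mapsto(T\omega,M_{\omega_0}(E)t)$ is continuous and has compact fibres, so it has an invariant probability measure projecting to $\mu$. Its disintegration $m_E(\omega)$ satisfies
\[
M_{\omega_0}(E)_*m_E(\omega)=m_E(T\omega)\quad\text{almost surely.}
\]
Apply Theorem \ref{ledr} to $T$, and then to $T^{-1}$ with the cocycle $M_{\omega_{-1}}(E)^{-1}$. It shows that $m_E(\omega)$ is almost surely a function of $(\omega_n)_{n\ge0}$, and also almost surely a function of $(\omega_n)_{n<0}$.

Given $\omega$, call a word $w$ of length $b-a$ a \emph{substitute} on $[a,b)$ if
\[
M_w(E)_*m_E(T^a\omega)=m_E(T^b\omega)\quad\text{for all }E\in\ZZ_0.
\]
Almost surely the true word $\omega_a\dots\omega_{b-1}$ is a substitute on every interval. Substitutes on adjacent intervals can be concatenated. Initial or final letters that agree with the true word can be deleted, giving a substitute on a shorter interval.

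Let $k$ be as in Condition III. Obtain $\omega'$ from $\omega$ by resampling the block $[0,k)$ according to its conditional law given the other coordinates. Then $\omega'$ has law $\mu$, and $\omega'\ne\omega$ with positive probability. Almost surely $m_E(\omega')=m_E(\omega)$ and $m_E(T^k\omega')=m_E(T^k\omega)$ for all $E\in\ZZ_0$. So $\omega_0'\dots\omega_{k-1}'$ is a substitute for $\omega$ on $[0,k)$.

By Poincar\'e recurrence, we can therefore find $\omega$ and four disjoint, non-adjacent intervals, each carrying a substitute different from the true word. Join the first two through the true word between them, do the same with the last two, and delete agreeing end letters. This gives intervals $[a_1,b_1)$ and $[a_2,b_2)$ with $b_1\le a_2$. Their true words $x,y$ and substitutes $x',y'$ form reduced pairs.

Let $w$ be the true word on $[b_1,a_2)$. For every $E\in\ZZ_0$, the matrices $G_1(E)$ and $G_2(E)$ of Lemma \ref{algebra} both preserve $m_E(T^{a_2}\omega)$. This contradicts the lemma. Hence $\ZZ$ is finite, and (c) is proved. \qed

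\section{Applications}

We now verify Condition III for four classes of potentials. In each of them Theorem \ref{main} gives localization on the whole spectrum, with the decay rate \eqref{rate}. The conditions are unchanged when the potential is multiplied by a non-zero constant, so the conclusions hold at every non-zero coupling.

\subsection{Independent potentials with heavy tails}

Let $(\xi_n)$ be independent, identically distributed and non-constant. Let $(y_n)$ be a stationary ergodic sequence independent of $(\xi_n)$, and put $\omega_n=y_n+\xi_n$. The product of a Bernoulli shift and an ergodic system is ergodic, so $(\omega_n)$ is ergodic. The value $\omega_0$ is not determined even by all the $y_n$ together with all the $\xi_n$, $n\neq0$. So Condition III holds with $k=1$.

\begin{theorem}
If $\log(1+|\xi_0|)$ and $\log(1+|y_0|)$ are integrable, then $H_\omega$ almost surely has Anderson localization.
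\end{theorem}

For $y=0$ this reduces the moment assumptions of \cite{CKM} and \cite{Hu} to the integrability of $\log\|A_1\|$.

\subsection{Absolutely regular potentials}

Let $\beta(k)$ be the total variation distance between the joint law of $(\omega_n)_{n\le0}$ and $(\omega_n)_{n\ge k}$ and the product of their laws. A stationary sequence is \emph{absolutely regular}, or \emph{weak Bernoulli}, if $\beta(k)\to0$. Such a sequence is ergodic. The class contains all finitely dependent stationary sequences and all functions of stationary aperiodic Harris recurrent Markov chains \cite{Br}.

Suppose that $\omega_0$ is non-constant, and choose an event $D\in\sigma(\omega_0)$ with $p=\mu(D)\in(0,1)$. The joint law of $(\omega_n)_{n\le-k}$, $\omega_0$ and $(\omega_n)_{n\ge k}$ is within $2\beta(k)$ of the product of the three marginals. If Condition III fails, then $D$ agrees almost surely with an event $D'\in\sigma(\omega_n:|n|\ge k)$. Under the product measure $D$ and $D'$ are independent, so $D\triangle D'$ has measure at least $\min\{p,1-p\}$. Hence $2\beta(k)\ge\min\{p,1-p\}$ for all $k$. Thus absolute regularity implies Condition III.

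\begin{theorem}
Every non-constant absolutely regular stationary potential with a finite logarithmic moment almost surely has Anderson localization, however slowly $\beta(k)$ tends to zero.
\end{theorem}

\subsection{Gibbs measures}\label{sfinite}

Let $\mathcal A\subset\R$ be finite with at least two elements. Let $\mu$ be an ergodic Gibbs measure on $\mathcal A^{\Z}$ for a shift-invariant absolutely summable interaction. By the Dobrushin--Lanford--Ruelle equations, every letter has positive conditional probability at the origin given all the other coordinates. So Condition III holds with $k=1$.

\begin{theorem}
For every such measure $\mu$, the operator $H_\omega$ almost surely has Anderson localization.
\end{theorem}

This includes the ergodic phases of the Ising chain with couplings $|i-j|^{-\alpha}$, for every $\alpha>1$ and at every positive temperature.

\begin{remark}
A similar verification applies to a fully supported ergodic measure with bounded distortion on a mixing subshift of finite type. Every admissible filling of a finite window has positive conditional probability. If the window is long, then any prescribed admissible word can be placed at its centre. So a non-constant locally constant sampling function gives a potential satisfying Condition III. This recovers the corresponding spectral localization theorem of \cite{ADZ2}, without the assumption of a fixed point.
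\end{remark}

\subsection{Functions of Gaussian sequences with long memory}

Let $(X_n)$ be a stationary Gaussian sequence with a spectral density $f$ such that $1/f$ is integrable. Such a sequence is ergodic. By Kolmogorov's interpolation formula, the conditional law of $X_0$ given $(X_n)_{n\ne0}$ is a non-degenerate Gaussian. Let $F:\R\to\R$ be a Borel function which is not constant Lebesgue almost everywhere, and put $\omega_n=F(X_n)$. Then Condition III holds with $k=1$.

\begin{theorem}
If $\log(1+|F(X_0)|)$ is integrable, then $H_\omega$ almost surely has Anderson localization.
\end{theorem}

For example, take $f(t)=|t|^{-\alpha}$ on $[-\pi,\pi]$ with $0<\alpha<1$, and $F=\lambda\operatorname{sign}$ with $\lambda\ne0$. This gives a two-valued potential whose correlations are not summable.

\begin{thebibliography}{99}

\bibitem{ADZ1} A. Avila, D. Damanik and Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent}, Invent. Math. 231 (2023), 851--927.

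\bibitem{ADZ2} A. Avila, D. Damanik and Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization}, arXiv:2402.00215.

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem{AS} J. Avron and B. Simon, \emph{Singular continuous spectrum for a class of almost periodic Jacobi matrices}, Bull. Amer. Math. Soc. 6 (1982), 81--85.

\bibitem{BS} J. Bourgain and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials}, Comm. Math. Phys. 215 (2000), 143--175.

\bibitem{Br} R. C. Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. 2 (2005), 107--144.

\bibitem{BDF} V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang and Z. Zhang, \emph{Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent}, Trans. Amer. Math. Soc. 372 (2019), 3619--3667.

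\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987), 41--66.

\bibitem{CL} R. Carmona and J. Lacroix, \emph{Spectral Theory of Random Schr\"odinger Operators}, Birkh\"auser, 1990.

\bibitem{CS} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983), 551--560.

\bibitem{DSS} D. Damanik, R. Sims and G. Stolz, \emph{Localization for discrete one-dimensional random word models}, J. Funct. Anal. 208 (2004), 423--445.

\bibitem{DLS} F. Delyon, Y. L\'evy and B. Souillard, \emph{Anderson localization for one- and quasi-one-dimensional systems}, J. Stat. Phys. 41 (1985), 375--388.

\bibitem{FQ} B. Fayad and Y. Qu, \emph{Continuous spectrum for a class of smooth mixing Schr\"odinger operators}, arXiv:1610.02462.

\bibitem{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

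\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983), 12--32.

\bibitem{GK} A. Gorodetski and V. Kleptsyn, \emph{Non-stationary Anderson localization}, Commun. Amer. Math. Soc. 5 (2025).

\bibitem{Hu} O. Hurtado, \emph{Localization for heavy-tailed Anderson models}, preprint, 2025.

\bibitem{HLSW} M. Hussain, B. Li, D. Simmons and B. Wang, \emph{Dynamical Borel--Cantelli lemma for recurrence theory}, Ergodic Theory Dynam. Systems 42 (2022), 1994--2008.

\bibitem{JZ} S. Jitomirskaya and X. Zhu, \emph{Large deviations of the Lyapunov exponent and localization for the 1D Anderson model}, Comm. Math. Phys. 370 (2019), 311--324.

\bibitem{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

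\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in: Lyapunov Exponents, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{PPW} Y. Peng, C. Wang and D. Piao, \emph{Anderson localization for Schr\"odinger operators with monotone potentials generated by the doubling map}, arXiv:2604.02839.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{SSB} C. Sadel and H. Schulz-Baldes, \emph{Positive Lyapunov exponents and localization bounds for strongly mixing potentials}, arXiv:math-ph/0702052.

\bibitem{Si83} B. Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm. Math. Phys. 89 (1983), 227--234.

\bibitem{Si85} B. Simon, \emph{Localization in general one dimensional random systems, I. Jacobi matrices}, Comm. Math. Phys. 102 (1985), 327--336.

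\bibitem{Si07} B. Simon, \emph{Equilibrium measures and capacities in spectral theory}, Inverse Probl. Imaging 1 (2007), 713--772.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\end{thebibliography}

\end{document}
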